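\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\title{On function field Zilber--Pink for abelian schemes in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\XX}{\mathbb X}
\newcommand{\OO}{\mathcal O}
\newcommand{\fr}{\mathfrak}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\td}{\operatorname{trdeg}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
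\newcommand{\pr}{\operatorname{pr}}
\begin{document}
\maketitle

\begin{abstract}
We prove the Zilber--Pink conjecture for flat subgroup schemes of abelian schemes in characteristic $p$, away from the fibres with an isotrivial factor. There is no restriction on the dimension of the base, on the Newton polygon, or on $p$-power torsion. When the generic fibre is isotypic, the result covers all algebraic subgroups of the fibres, flat or not. The relative Mordell--Lang conjecture in characteristic $p$ follows. The main ingredients are an Ax--Schanuel theorem for nilpotent cocycles, D'Addezio's parabolicity theorem, and an analysis of the scales of inseparability in an ultraproduct of function fields.
\end{abstract}

\section{Introduction}

This paper is about the statement which lies behind both Mordell--Lang and Manin--Mumford in positive characteristic. Let $x$ be a section of an abelian scheme over a variety $X$, contained in no proper subgroup of the generic fibre. For $x$ to fall into a subgroup of codimension $c$ should cost $c$ conditions on $X$. Pink \cite{Pink} conjectured, in characteristic $0$, that the places where it costs less are not Zariski dense, even when all flat subgroup schemes are taken together. Over $\F_p^{\alg}$ every point of an abelian variety is torsion, so in characteristic $p$ one has to discount the isotrivial parts of the fibres. We prove that no other correction is needed.

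Function field Mordell--Lang for prime-to-$p$ division points is due to Hrushovski \cite{Hr}, and Manin--Mumford to Pink--R\"ossler \cite{PR} and Scanlon \cite{Sc}. Benoist, Bouscaren and Pillay \cite{BBP} derived the first from the second. They also recalled the question of allowing all division points, which goes back to \cite{AV} and was studied in \cite{GM}, \cite{Ro}, \cite{Am}. These results concern a single abelian variety. Our concern is with families, and with subgroups of every dimension.

In characteristic $0$, relative Manin--Mumford is a theorem of Gao and Habegger \cite{GH}, and a proof of Zilber--Pink for a single abelian variety has been announced in \cite{OAI}. As far as we know, Pink's conjecture for abelian schemes is open there, as is the relative Mordell--Lang conjecture of \cite[\S7]{BCGT}. In characteristic $p$, Ax--Schanuel statements appear in \cite{Ko}, \cite{BNS} and \cite{Green}. The last of these also discusses unlikely intersections in tori and in products of modular curves.

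Here is the plan of the proof. Comparing the $p$-divisible group of $(A,x)$ at two infinitely close points gives a cocycle with values in a nilpotent group. In the ordinary case this is the system of Serre--Tate parameters. In general the group is that of Caraiani and Scholze \cite{CS}, and its link with monodromy was found by D'Addezio and van Hoften \cite{DvH}. Section~\ref{AS} proves an Ax--Schanuel theorem for such cocycles. The commutative step follows Ax \cite{Ax} and the jet argument of Pillay and Ziegler \cite{PZ}; see also \cite{Zi} for the use of formal groups in Mordell--Lang. The noncommutative step rests on the fact that a bracket which raises slopes cannot be H\"older continuous.

In Section~\ref{ZP} we take an ultraproduct of supposed counterexamples. Different coordinates may then be inseparable to infinitely different degrees. We bring them to a common scale by nonstandard powers of Frobenius. This can make distinct factors of $A$ isogenous, so that some relations get counted twice. A submodularity argument shows that enough dimensions are then counted twice as well.

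\section{Preliminaries}\label{prelim}

Throughout, $k=\F_p^{\alg}$ and $K$ is an algebraically closed field containing $k$. An abelian variety is \emph{isotrivial} if it is isogenous to one defined over $k$, \emph{traceless} if it has no nonzero isotrivial factor, and \emph{isotypic} if it is isogenous to a power of a simple abelian variety. A point \emph{generates} an abelian variety if it lies in no proper algebraic subgroup. All these words refer to an algebraic closure of the ground field.

Let $X$ be an irreducible variety over $K$. We consider the following situation:
\begin{itemize}
\item[$(*)$] $A=A_1\times\dots\times A_h$ is an abelian scheme over $X$, the generic fibres of the $A_j$ are isotypic and pairwise without common factor, and the section $x=(x_1,\dots,x_h)$ generates the generic fibre of $A$.
\end{itemize}
Every abelian scheme becomes isogenous to such a product over a finite cover of a dense open set. For a point $\xi$ of the scheme $X$, let $c_j(\xi)$ be $0$ if $A_{j,\xi}$ is isotrivial. Otherwise let it be the codimension in $A_{j,\xi}$ of the Zariski closure of $\Z x_j(\xi)$.

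\begin{Theorem}\label{main}
Assume $(*)$ with $K=k$. There is a dense open $U\subseteq X$ such that for every point $\xi$ of the scheme $U$,
$$c_1(\xi)+\dots+c_h(\xi)\le \operatorname{codim}_X\overline{\{\xi\}}.$$
\end{Theorem}

\begin{Corollary}[Zilber--Pink]\label{pink}
Let $X$ be an irreducible variety over $K$, $A$ an abelian scheme over $X$, and $x$ a section which generates the generic fibre. Consider the $z\in X(K)$ such that $A_z$ is traceless and $x(z)$ lies in a flat subgroup scheme of codimension $>\dim X$. These points are not Zariski dense in $X$.

If the generic fibre is isotypic, the same holds for the $z$ such that $A_z$ is not isotrivial and $x(z)$ lies in some algebraic subgroup of $A_z$ of codimension $>\dim X$.
\end{Corollary}

For a subvariety $X$ of an abelian scheme, one applies this to the tautological section over $X$.

\begin{Corollary}[Relative Mordell--Lang]\label{rml}
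Let $A$ be an abelian scheme of relative dimension $>\dim X$ over an irreducible $K$-variety $X$. Let $x\in A(X)$, and let $\Gamma\subseteq A(X)$ be a finitely generated group. Write $\mathcal E$ for the endomorphism ring of the geometric generic fibre, and suppose that $\psi x\notin\mathcal E\Gamma$ for all nonzero $\psi\in\mathcal E$. Then the $z\in X(K)$ such that $A_z$ is traceless and a positive multiple of $x(z)$ lies in $\Gamma(z)$ are not Zariski dense.
\end{Corollary}

The case $\Gamma=0$ is relative Manin--Mumford. The case of a constant family is Mordell--Lang with all division points (see Section~\ref{end}).

\begin{Remark}
The factors $A_j$ have to be treated separately in Theorem~\ref{main}. Let $E$ be a non-isotrivial elliptic scheme over a curve $C$, with a section $y$ generating $E^2$, all over a finite field. Take $X=C\times C$, $A=E^2\times E^2$ and $x=(y,y)$. The graphs of the powers of Frobenius are dense in $X$, and along each of them $x$ lies in a subgroup of codimension $2$.
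\end{Remark}

\subsection{Passing to the formal framework, cocycles}

Fix $s\ge1$, to be taken sufficiently divisible, and put $\kappa=\F_{p^s}$. Rings are $\kappa$-algebras, and embeddings are $\kappa$-linear. We use covariant Dieudonn\'e theory, with $\Q_p/\Z_p$ of slope $0$ and $\mu_{p^\infty}$ of slope $1$. Call a $p$-divisible group over $\kappa$ \emph{standard} if it is a product of isoclinic groups, the $p^s$-Frobenius being $p^{s\lambda}$ on the factor of slope $\lambda$. Up to isogeny these form a semisimple category, whose morphisms do not change under field extension. We identify its objects with their isocrystals.

For an isocrystal $N$ we write $N_\lambda$ for the part of slope $\lambda$, and $N^+$ for the part of positive slopes. If $V$ has slopes in $(0,1]$, then $\dim V$ \emph{always means the dimension of the formal group}, that is, the sum of the slopes. A Lie algebra in isocrystals with slopes in $(0,1]$ is nilpotent, since the bracket adds slopes. Subalgebras and ideals are always sub-isocrystals.

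For a perfect ring $P$, a \emph{perfect series} is an element of $P[[T^{1/p^\infty}]]$, the $(T)$-adic completion of $P[T_1^{1/p^\infty},\dots,T_d^{1/p^\infty}]$. A \emph{test ring} $\OO$ is the valuation ring of a complete algebraically closed field with a nontrivial real valuation $v$. On tuples $v$ is the minimum. A perfect series $f$ without constant term, with coefficients in a subfield of $\OO$, satisfies
\begin{equation}\label{holder}
v(f(T))\ge\varepsilon\, v(T)
\end{equation}
whenever $v(T)>0$, for some $\varepsilon>0$ depending only on the exponents in $f$.

Let $R$ be a perfect ring, complete for a finitely generated ideal $J$. For $V$ with slopes in $(0,1]$, let $V(R)$ be the group of points of the formal group with topologically nilpotent coordinates. Isogenies are bijective on such points, so $V(R)$ is a $\Q_p$-vector space. If $V$ has the single slope $\lambda$ and $0\ne w\in V(\OO)$, then
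\begin{equation}\label{growth}
v(p^nw)\asymp p^{n/\lambda}\qquad(n\to\infty).
\end{equation}

\begin{Fact}[{\cite[\S\S3--4]{SW}, \cite[\S\S4.1--4.2]{CS}}]\label{cs}
(i) A morphism $V\otimes V'\to Z$ induces a natural bilinear map $V(R)\times V'(R)\to Z(R)$, given by perfect series. If the morphism is nonzero, so is the map on any test ring.

(ii) Let $\XX$ be standard, with isocrystal $N$. Consider the self-quasi-isogenies of $\XX_{R/J}$ which are the identity modulo nilpotents. The logarithm identifies them with $(\End N)^+(R)$.
\end{Fact}

Both parts come from the description of $V(R)$ as a Frobenius eigenspace in $V\otimes B^+_{\rm cris}(R/J)$. For a test ring $B^+_{\rm cris}$ is a domain, and this eigenspace spans $V$ over its fraction field. If $\fr u$ is a Lie algebra with slopes in $(0,1]$, we regard $\fr u(R)$ as a group by the Campbell--Hausdorff formula.

From now on the letter $P$, with or without decorations, denotes an algebraically closed field of finite transcendence degree over $k$. A \emph{pair} on $P$ consists of two embeddings $a,b$ of $P$ in a test ring which agree modulo the maximal ideal $\fr m$. Its \emph{equalizer} is $\{f\in P:a(f)=b(f)\}$. Let $t=(t_1,\dots,t_d)$ be a transcendence basis. For fixed $a$, Hensel's lemma shows that $b\mapsto b(t)-a(t)$ is a bijection onto $\fr m^d$. We put $v(a,b)=v(b(t)-a(t))$. If $f$ is a perfect series over $P$, then $f^a$ is obtained by applying $a$ to its coefficients, and $f(a,b)=f^a(b(t)-a(t))$. A series is determined by these values.

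\begin{Definition}
Let $\fr u$ be a Lie algebra with slopes in $(0,1]$. A \emph{cocycle} on $P$ is an element $g\in\fr u(P[[T^{1/p^\infty}]])$ such that $g(a,c)=g(a,b)g(b,c)$ for all pairs $(a,b),(b,c)$. On a set of pairs, $g$ \emph{generates} the smallest subalgebra containing its values. For $P'\subseteq P$, we write $\fr u(g/P')$ for the subalgebra generated on the pairs which agree on $P'$. We say that $g$ is \emph{defined over} $P'$ if it comes from a cocycle on $P'$ by restriction of pairs.
\end{Definition}

None of this depends on $t$. If $t$ extends a basis $t'$ of $P'$, then $g$ is defined over $P'$ exactly when it involves only the variables $T'$ and has its coefficients in $P'$.

\subsection{The cocycle of an abelian variety with a point}\label{motive}

Let $M=(A,x)$ be an abelian variety over $P$ with a point. We view it as the $1$-motive $[\Z\to A]$. Its $p$-divisible group $G$ is an extension of $\Q_p/\Z_p$ by $A[p^\infty]$. We write $N(M)$ and $N(A)$ for the isocrystals of $G$ and $A[p^\infty]$. Note that $\dim N(A)^+=\dim A$. The product of $(A,x)$ and $(A',x')$ is $(A\times A',(x,x'))$.

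Choose a finitely generated ring $S\subseteq P$, \'etale over some $\kappa[t^{1/p^r}]$, over which $M$ is defined with constant Newton polygon. Let $S^\natural\subseteq P$ be the perfection of the union of its finite \'etale extensions. By \cite{OZ} there is an isogeny $\iota$ from a standard group to $G$ over $S^\natural$. Let $a,b:S^\natural\to R$ agree modulo topologically nilpotent elements. They agree on $S$ modulo an ideal of definition, and there $a^*G=b^*G$. So Fact~\ref{cs} defines
$$g_M(a,b)=\log\big((a^*\iota)^{-1}\circ b^*\iota\big)\in(\End N(M))^+(R).$$
This is given by a perfect series with coefficients in $S^\natural$, and it is a cocycle on $P$. It is compatible with morphisms of $1$-motives, and changing $\iota$ conjugates it. Let $\fr u(M)$ be the Lie algebra it generates. Similarly we have $g_A$ and $\fr u(A)$.

The $F$-isocrystal of $M$ on $\operatorname{Spec}S$ is overconvergent, and that of $A$ is semisimple as an overconvergent object (see \cite{Am}). Let $\fr g(M)\subseteq\End N(M)$ be the Lie algebra of the monodromy group of the overconvergent isocrystal, with Frobenius forgotten. It is a sub-isocrystal. Define $\fr g(A)$ in the same way.

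These algebras do not change on passing to a dense open set \cite[\S5]{Ke}, a finite \'etale cover, or a Frobenius pullback. A dominant morphism has a section after such changes, so they depend neither on $S$ nor on $P$. The algebra of a product projects onto that of each factor.

\begin{Fact}\label{mono}
(i) $\fr g(A)$ is semisimple.

(ii) The kernel of $\fr g(M)\to\fr g(A)$ is $N(B)\subseteq N(A)$, where $B$ is the identity component of the Zariski closure of $\Z x$.

(iii) $\fr u(M)=\fr g(M)^+$ and $\fr u(A)=\fr g(A)^+$.
\end{Fact}

\noindent{\em Comments.} Part (i) follows from semisimplicity and the global monodromy theorem, which says that the radical of the geometric monodromy group is unipotent \cite{DA1}.

Part (ii) is the usual Kummer theory; compare \cite[\S2]{Am}. The kernel $W$ is contained in $N(B)$. By (i), after a finite \'etale cover the extension $N(M)/W$ splits as an isocrystal on $S$. It then splits as an $F$-isocrystal, because $N(A)$ has nonzero weight. By semisimplicity and the Tate conjecture \cite[Theorem 2.6]{dJ}, $W$ is the kernel of some $e\in\End(A)\otimes\Q_p$. Thus $ex$ has trivial Kummer class. By Mordell--Weil it is zero in $A(\operatorname{Frac}S)\otimes\Q_p$, so $e$ kills $N(B)$.

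Part (iii) is a variant at the generic point of a result of \cite{DvH}, and we give the deduction. The parabolicity theorem \cite[Theorem 1.1.1]{DA2} says that for an overconvergent $F$-isocrystal with constant slopes, the convergent monodromy group is the stabilizer of the slope filtration in the overconvergent one (Frobenius being forgotten in both). Let $H$ be the monodromy group of the convergent $F$-isocrystal of $M$, Frobenius included. Let $H'$ be the subgroup acting trivially on the graded pieces of the slope filtration. Constant $F$-isocrystals are split by slopes, so $H'$ lies in the geometric monodromy group. Hence $\Lie H'=\fr g(M)^+$.

By \cite{Dr}, isocrystals on $S$ embed fully faithfully in isocrystals on $S^{\rm perf}$ with a descent datum over $A_{\rm cris}(S^{\rm perf}\otimes_SS^{\rm perf})$. For $M$ this datum, read through $\iota$, is $\exp g_M$. It respects tensor operations and subquotients, so $\fr u(M)\subseteq\Lie H'$.

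Suppose the inclusion is strict. Then $\fr u(M)+[\Lie H',\Lie H']$ is a proper ideal. It is stable under $H$, since the Galois group of $S^\natural$ only changes $\iota$. Let $E$ be a nonzero isoclinic component of the quotient. The affine action of $H$ on $E$ gives a nonsplit extension of the unit object by an $F$-isocrystal of nonzero slope. It splits over $S^{\rm perf}$, and the descent datum fixes the splitting because $g_M$ maps to $0$ in $E$. So it splits over $S$, a contradiction.

\section{Ax--Schanuel for nilpotent cocycles}\label{AS}

\begin{Theorem}\label{ax}
Let $g$ be a cocycle on $P$, and let $(a_0,b_0)$ be a pair with equalizer $P_0\ne P$. If a subalgebra $\fr h\subseteq\fr u(g/P_0)$ contains $g(a_0,b_0)$, then
$$\dim\fr u(g/P_0)-\dim\fr h<\td(P/P_0).$$
\end{Theorem}

We will cut down the set of pairs one commutative quotient at a time. Fix a transcendence basis $t$. A \emph{foliation} $Y$ is a radical ideal $I\subseteq P[[T]]$ such that, for every test ring, the pairs at which $I$ vanishes form an equivalence relation on the embeddings of $P$. We write $(a,b)\in Y$ for these pairs, and we also use $Y$ for the formal scheme defined by $I$. For example, the pairs which agree on $P'$ form a foliation if $t$ extends a basis of $P'$.

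\begin{Lemma}\label{smooth}
Foliations are formally smooth. So if $Y'\subseteq Y$ are foliations of dimensions $n'\le n$, we can order the variables so that $Y'$ is a graph over $T_1,\dots,T_{n'}$ and $Y$ is a graph over $T_1,\dots,T_n$.
\end{Lemma}

\begin{proof}
Fix $a:P\to\OO$ and put $C=\operatorname{Frac}\OO$. The zero set of $I^a$ in $\fr m^d$ is a nonempty reduced rigid space, so it has a smooth point $b(t)-a(t)$. Translation by this point identifies it with the zero set of $I^b$. As $P$ is algebraically closed, $I^b$ generates a radical ideal of $C[[T]]$. By the Nullstellensatz $C[[T]]/(I^b)$ is the completed local ring at the smooth point. Hence $P[[T]]/I$ is regular.
\end{proof}

An \emph{additive cocycle} on $Y$ is a perfect series $\beta$ on $Y$, with values in a commutative $V$, such that $\beta(a,c)=\beta(a,b)+\beta(b,c)$ for $(a,b),(b,c)\in Y$.

\begin{Lemma}\label{additive}
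Let $\beta$ be an additive cocycle on $Y$ which generates $V$.

(i) The exponents in $\beta$ have bounded denominators. So, after applying a power of Frobenius, $\beta$ is an ordinary formal map from $Y$ to a formal group $\XX$ representing $V$.

(ii) There is $\varepsilon>0$ such that, for each $a:P\to\OO$, each $w\in V(\OO)$ is a $\Z$-linear combination of values $\beta(a,b_i)$ with $(a,b_i)\in Y$ and $v(a,b_i)\ge\varepsilon v(w)$.
\end{Lemma}

\begin{proof}
(i) Let $T$ now denote the coordinates on $Y$. As $\beta$ has no constant term, its coordinates lie in the ideal $(T^{1/p^r})$ for some $r$. The cocycle identity then gives $\beta(T)\equiv\beta(\tilde T)$ modulo $(T^{1/p^r}-\tilde T^{1/p^r})$, for a second set of variables $\tilde T$. Since $P[[T^{1/p^\infty}]]$ is topologically free over $P[[T^{1/p^r}]]$, on a basis containing $1$, the coordinates of $\beta$ lie in $P[[T^{1/p^r}]]$.

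(ii) Let $\Lambda\subseteq\XX(P[[u]])$ be the group generated by the images under $\beta$ of the formal arcs in $Y$. Let $H$ be the smallest closed formal subscheme through which all elements of $\Lambda$ factor. It is reduced. It is a subgroup, because $\Lambda$ is a group stable under substitutions in $u$. So it is a $p$-divisible subgroup containing the image of $\beta$, and $H=\XX$.

Choose $\omega_1,\dots,\omega_r\in\Lambda$, with $r$ maximal, such that the map $(u_1,\dots,u_r)\mapsto\sum\omega_i(u_i)$ is finite. Let $W$ be its image. For $\omega\in\Lambda$, maximality gives a nonzero arc along which $\sum\omega_i(u_i)=\omega(u)$. Finiteness forces $u\ne0$ on this arc, so $\omega$ factors through $W$. Thus $W=\XX$, and our map is finite and surjective. Every $w$ therefore has a preimage $(u_i)\in\fr m^r$. A power of each $u_i$ lies in the ideal generated by the coordinates of the map, so $v(u_i)\ge\varepsilon v(w)$.
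\end{proof}

\begin{Proposition}\label{normal}
Let $Y'\subseteq Y$ be foliations, on which a cocycle $g$ generates $\fr l$ and $\fr u$ respectively. Suppose there is $\varepsilon>0$ with the following property: whenever $(a,b)\in Y'$ and $(b,b')\in Y$, there is $a'$ with $(a',b')\in Y'$ and $v(a,a')\ge\varepsilon v(b,b')$. Then $\fr l$ is an ideal of $\fr u$.
\end{Proposition}

\begin{proof}
Suppose not. Let $\fr i$ be the ideal generated by $\fr l$, and let $\lambda$ be the least slope with $\fr l_\lambda\ne\fr i_\lambda$. Divide by $\fr l_\lambda$ and by all slopes $>\lambda$. Then $\fr i=\fr l\times Z$, with $Z$ central of slope $\lambda$. Let $\pr:\fr i\to Z$ be the projection. As $\fr l$ is still not an ideal, $\pr[\fr u,\fr l]\ne0$.

Fix $b$. Call a function $\psi(b')$, defined for $(b,b')\in Y$, \emph{small} if $v(\psi(b'))\ge\varepsilon'v(b,b')$ for some $\varepsilon'>0$. Put $y=g(b,b')$, and for $\ell\in\fr l(\OO)$ put
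$$\psi_\ell(b')=\pr(y^{-1}\ell y).$$
We claim that every $\psi_\ell$ is small. First let $\ell=g(a,b)$ with $(a,b)\in Y'$. Choose $a'$ as in the hypothesis and put $y_1=g(a,a')$. Then
$$(y_1^{-1}y)(y^{-1}\ell y)=g(a',b')\in\fr l(\OO).$$
So $\psi_\ell=-\pr(y_1^{-1}y)$, which is small by (\ref{holder}). Next, $\ell\mapsto\psi_\ell$ is a homomorphism which kills $[\fr l,\fr l](\OO)$. By Lemma~\ref{additive}(ii) on $Y'$, the elements $g(a,b)$ generate $\fr l(\OO)$ modulo $[\fr l,\fr l](\OO)$. This proves the claim.

Let $\mu$ be the largest slope with $\pr[\fr u,\fr l_\mu]\ne0$. For $\ell\in\fr l_\mu(\OO)$ the iterated brackets drop out, so $\psi_\ell=\pr[\ell,y]$. By the Jacobi identity, $\pr[\ell,\cdot\,]$ factors through $V=\fr u/[\fr u,\fr u]$. By the claim and Lemma~\ref{additive}(ii) on $Y$, there is $\varepsilon''>0$ with
$$v(\pr[\ell,w])\ge\varepsilon''v(w)\quad\text{for all }w\in V(\OO).$$
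By Fact~\ref{cs}(i) we can choose $\ell$ and $w_0\in V_{\lambda-\mu}(\OO)$ with $\pr[\ell,w_0]\ne0$. Take $w=p^nw_0$. By (\ref{growth}) the left side grows like $p^{n/\lambda}$ and the right side like $p^{n/(\lambda-\mu)}$. This is impossible, as $\mu>0$.
\end{proof}

\begin{Corollary}\label{fields}
Let $g$ be a cocycle on $P$ which generates $\fr u$.

(i) For $P'\subseteq P$, the algebra $\fr u(g/P')$ is an ideal of $\fr u$. It is the smallest ideal modulo which $g$ is defined over $P'$.

(ii) If $g$ is defined over $P_1$ and over $P_2$, it is defined over $P_1\cap P_2$. So it has a smallest algebraically closed field of definition.
\end{Corollary}

\begin{proof}
(i) Let $t=(t',t'')$ with $t'$ a basis of $P'$. Proposition~\ref{normal} applies, with $Y$ the set of all pairs: take $a'(t')=b'(t')$ and $a'(t'')=a(t'')$. Now divide by $\fr u(g/P')$. Then $g(a,b)$ does not change when $b$ is moved over $P'$, so $g$ involves only $T'$. It does not change when $a$ is moved over $P'$, so its coefficients lie in $P'$. Minimality is clear.

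(ii) Work in a large algebraically closed field. The automorphisms fixing $P_1$, and those fixing $P_2$, generate a group which preserves $g$. Among the conjugates of $P_1$ under this group choose $P_3$ of maximal transcendence degree over $P_1P_2$. By maximality $P_3$ is independent from $P_1P_2$ both over $P_1$ and over $P_2$. Hence it is independent from $P_1$ over $P_1\cap P_2$. As $g$ is defined over $P_1$ and $P_3$, we conclude by writing it in a basis adapted to $P_1\cap P_2$, $P_1$ and $P_3$.
\end{proof}

We return to Theorem~\ref{ax}, with $t$ extending a basis of $P_0$. The next result is its commutative case.

\begin{Proposition}\label{abelian}
Let $Y$ be a foliation which contains $(a_0,b_0)$, and all of whose pairs agree on $P_0$. Let $\beta$ be an additive cocycle on $Y$ which generates $V$, with $\beta(a_0,b_0)=0$. Then the kernel $Y'$ of $\beta$ is a foliation of dimension $\dim Y-\dim V$. Moreover $\beta:Y\to V$ has a section given by perfect series over $P$ without constant term.
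\end{Proposition}

\begin{proof}
By Lemma~\ref{additive}(i) we may view $\beta$ as an ordinary map to $\XX$, and $Y'$ is a foliation. Order the variables as in Lemma~\ref{smooth}, and let $\Sigma\subseteq Y$ be given by $T_1=\dots=T_{n'}=0$. For each $(a,b)\in Y$ there is exactly one $c$ with $(b,c)\in Y'$ and $(a,c)\in\Sigma$. So $\beta|_\Sigma$ is finite and injective on points. If $W\subseteq\XX_P$ is its image, then $W^a(\OO)$ is the set of all $\beta(a,b)$ with $(a,b)\in Y$. It follows that
$$W^a(\OO)=\beta(a,b)+W^b(\OO)\quad\text{for }(a,b)\in Y.$$

In particular $W^{a_0}(\OO)=W^{b_0}(\OO)$. As in Lemma~\ref{smooth}, the ideals of $W^{a_0}$ and $W^{b_0}$ are then equal. Truncate the ideal of $W$ at any finite order and take its basis in reduced echelon form. The coefficients have the same image under $a_0$ and $b_0$, so they lie in $P_0$. Thus $W$ is defined over $P_0$, and $W^a=W^b$ for all $(a,b)\in Y$.

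The displayed equation now says that $W$ is a subgroup. It is reduced and contains the image of $\beta$, so $W=\XX$. Hence $\dim\Sigma=\dim V$. The map $\beta|_\Sigma$ is finite and bijective, so it is purely inseparable and has an inverse in perfect series.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ax}]
By nilpotence there is a chain $\fr u(g/P_0)=\fr k_0\supseteq\dots\supseteq\fr k_m=\fr h$, each term an ideal in the previous one with commutative quotient. Let $Y_i$ be the set of pairs which agree on $P_0$ and at which $g$ lies in $\fr k_i$. We show by induction that $Y_i$ is a foliation of dimension $\td(P/P_0)-\dim\fr k_0/\fr k_i$, on which $g$ generates $\fr k_i$. This suffices: $Y_m$ contains $(a_0,b_0)$, so it has positive dimension.

The case $i=0$ is clear. Assume the assertion for $i$. Let $\beta$ be the image of $g|_{Y_i}$ in $V=\fr k_i/\fr k_{i+1}$. By Proposition~\ref{abelian}, $Y_{i+1}$ is a foliation of the right dimension. Let $\fr l\subseteq\fr k_{i+1}$ be the algebra which $g$ generates on it.

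Given $(a,b)\in Y_{i+1}$ and $(b,b')\in Y_i$, use the section of $\beta$ to choose $a'$ with $\beta(a,a')=\beta(b,b')$. Then $(a',b')\in Y_{i+1}$, and $v(a,a')\ge\varepsilon v(b,b')$ by (\ref{holder}). So $\fr l$ is an ideal of $\fr k_i$, by Proposition~\ref{normal}.

Suppose $\fr l\ne\fr k_{i+1}$. Choose an ideal $\fr l'$ of $\fr k_i$, with $\fr l\subseteq\fr l'\subsetneq\fr k_{i+1}$, such that $\fr k_{i+1}/\fr l'$ is central in $\fr k_i/\fr l'$. Composing the section of $\beta$ with $g$ gives a perfect series $f:V\to\fr k_i/\fr l'$ over $P$. As $g$ is trivial modulo $\fr l'$ on $Y_{i+1}$, we have $g(a,b)=f^a(\beta(a,b))$ modulo $\fr l'$ on all of $Y_i$. The cocycle identity becomes
$$f^a(\beta(a,b)+w)=f^a(\beta(a,b))\,f^b(w).$$
At $(a_0,b_0)$ this gives $f^{a_0}=f^{b_0}$, so $f$ has coefficients in $P_0$. Then $f^a=f^b$ throughout $Y_i$, and $f^a$ is a homomorphism. It splits the central extension $(\fr k_i/\fr l')(\OO)\to V(\OO)$. By Fact~\ref{cs}(i), $\fr k_i/\fr l'$ is commutative.

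So Proposition~\ref{abelian} applies to $g$ modulo $\fr l'$, whose kernel is again $Y_{i+1}$. It gives $\dim Y_i-\dim Y_{i+1}=\dim\fr k_i/\fr l'>\dim V$, a contradiction.
\end{proof}

\section{Deriving Zilber--Pink from Ax--Schanuel}\label{ZP}

\subsection{Monodromy over a subfield}

We work inside an algebraically closed field $\Omega$.

\begin{Lemma}\label{isog}
For an abelian variety $A$ over $\Omega$, there is a smallest algebraically closed subfield $F(A)$ over which $A$ is defined up to isogeny.
\end{Lemma}

\begin{proof}
After an isogeny, $A[p^\infty]$ is isomorphic to a standard group $\XX$. Let $F(A)$ be the smallest algebraically closed field of definition of this $A$. Suppose $A$ is isogenous to $A'$, defined over an algebraically closed $F'$. We may assume $A'[p^\infty]\cong\XX$ over $F'$. The $p$-part of the kernel of an isogeny $A'\to A$ is then the kernel of an endomorphism of $\XX$. So it is defined over $F'$, and so is $A$.
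\end{proof}

Let $M=(A,x)$ be defined over $P\subseteq\Omega$, and let $\Omega'\subseteq\Omega$ be any algebraically closed subfield. We put
$$\fr u(M/\Omega')=\fr u(g_M/P\cap\Omega').$$
By Corollary~\ref{fields} this does not depend on $P$. For a product it projects onto the corresponding algebra of each factor.

\begin{Definition}
A \emph{block} of $A$ is a minimal ideal $\alpha$ of $\fr g(A)$ with $\alpha^+\ne0$. An ideal $\fr a$ of $\fr u(M)$ is \emph{good} if $\fr a=\fr b^+$ for an ideal $\fr b$ of $\fr g(M)$ which meets $N(A)$ in the isocrystal of an abelian subvariety. We call this subvariety $B(\fr a)$. We write $\Bl(\fr a)$ for the set of blocks contained in the image of $\fr b$ in $\fr g(A)$.
\end{Definition}

Both invariants are determined by $\fr a$, and
\begin{equation}\label{dim}
\dim\fr a=\dim B(\fr a)+\sum_{\alpha\in\Bl(\fr a)}\dim\alpha^+.
\end{equation}
By Fact~\ref{mono}, $\fr g(M)$ is the sum of a commutative radical and a semisimple Levi subalgebra. Every ideal is the sum of its intersections with these two. Hence good ideals form a lattice, and $B$ and $\Bl$ are lattice homomorphisms. Here the meet of two abelian subvarieties is the reduced identity component of their intersection. By (\ref{dim}), the two invariants together detect inclusions.

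Under projection to a factor of $M$, images and preimages of good ideals are good, and their invariants are the images and preimages of the invariants. A block either maps to zero or maps isomorphically onto a block. In the second case we say that it \emph{survives}. Distinct surviving blocks have distinct images.

\begin{Lemma}\label{good}
The ideal $\fr u(M/\Omega')$ is good. Write $B(M/\Omega')$ for its abelian subvariety. If $x$ generates $A$, and no simple factor $C$ of $A$ has $F(C)\subseteq\Omega'$, then $B(M/\Omega')=A$.
\end{Lemma}

\begin{proof}
Put $P'=P\cap\Omega'$. Let $\hat P$, with $\hat M=(\hat A,\hat x)$, be a copy of $P$ and $M$ over $P'$, independent from $P$ over $P'$. We claim that
$$\fr u(M/P')=\{y:(y,0)\in\fr u(M\times\hat M)\}.$$
For $\subseteq$, use the pairs which agree on $\hat P$. For $\supseteq$, note that modulo $\fr u(M/P')$ the cocycles of $M$ and $\hat M$ coincide, by Corollary~\ref{fields}(i).

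Now apply Fact~\ref{mono} to $M\times\hat M$. It shows that $\fr u(M/P')$ is good. Its abelian subvariety is the identity component of the intersection of $A\times0$ with the closure of $\Z(x,\hat x)$. Under the last hypotheses $A$ and $\hat A$ have no common factor, by Lemma~\ref{isog}. So $(x,\hat x)$ generates $A\times\hat A$.
\end{proof}

If $A$ and $A'$ have no common factor, every abelian subvariety of $A\times A'$ is a product. So in that case
\begin{equation}\label{prod}
B(M\times M'/\Omega')=B(M/\Omega')\times B(M'/\Omega').
\end{equation}

\subsection{Scales of inseparability}

Let $k_n$ be algebraically closed fields containing $k$, and let $K_n=k_n(z)^{\alg}$. Let $\Omega\supseteq\Omega_\infty$ be the ultraproducts of the $K_n$ and the $k_n$ along a nonprincipal ultrafilter. Limits, and the words ``almost all'', refer to this ultrafilter. Theorem~\ref{main} will come from the following.

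\begin{Proposition}\label{core}
Let $F\subseteq\Omega$ be algebraically closed of finite transcendence degree. Let $M=(A,x)$ be the product of $M_j=(A_j,x_j)$, $1\le j\le h$, over $F$. Assume that the $A_j$ are isotypic and pairwise without common factor, that $x$ generates $A$, and that $F(A_j)\not\subseteq\Omega_\infty$ for each $j$.

Represent $M_j$ by a sequence $(A_{j,n},x_{j,n})$ over the $K_n$. Suppose that $x_{j,n}$ lies in an algebraic subgroup of codimension $c_j>0$ for almost all $n$. Then
$$c_1+\dots+c_h<\td(F/F\cap\Omega_\infty).$$
\end{Proposition}

The proof ends in Section~\ref{sorting}. For $f\in K_n$, the \emph{level} of $f$ is the largest $m\in\Z$ such that $f\in(k_n(z)^{\rm sep})^{p^m}$, or $\infty$ if $f\in k_n$. Let $\tau_n:K_n\to K_n[[u^{1/p^\infty}]]$ be the Taylor expansion over $k_n$ with $z\mapsto z+u$. If $f$ has level $m$, then $\tau_nf-f$ is a series in $u^{p^m}$ of order exactly $p^m$.

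Elements of $\Omega$ have levels in $\Z^*\cup\{\infty\}$, where $\Z^*$ is the ultrapower of $\Z$. Write $m\gg m'$ if $m-m'$ exceeds every integer. Let $\Omega_{>m}$ be the set of elements of level $\gg m$, and $\Omega_{\ge m}$ the set of those whose level is not $\ll m$. These are the maximal perfect subfield and the perfect closure of a separably closed field, so both are algebraically closed. Taking limits of coefficients gives a homomorphism
$$\tau:\Omega_{\ge0}\to\Omega[[u^{1/p^\infty}]].$$
Embed the target in a test ring. Then $(\mathrm{id},\tau)$ is a pair, with equalizer $\Omega_{>0}$.

For $m=(m_n)\in\Z^*$, let $\sigma^m$ be the automorphism $(f_n)\mapsto(f_n^{p^{m_n}})$ of $\Omega$. It adds $m$ to levels. As $F$ has finite transcendence degree, there are $m_1\gg\dots\gg m_r$ and a chain
$$F\cap\Omega_\infty=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_r=F$$
with $F_i=F\cap\Omega_{\ge m_i}$ and $F_{i-1}=F\cap\Omega_{>m_i}$. Every element of $F\setminus F_0$ has level at finite distance from some $m_i$. We call the $m_i$ the \emph{scales} of $F$, and we take them divisible by $s$.

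Put $M^i=\sigma^{-m_i}M$, with the trivialization transported from $M$. Use the same notation for factors of $M$ and $A$. Then
$$\fr u(M^i/\Omega_{>0})=\fr u(M/F_{i-1}),\qquad \fr u(M^i/\Omega_{\ge0})=\fr u(M/F_i).$$
Let $\tilde M=(\tilde A,\tilde x)$ be the product of the $M^i$. It is defined over $P$, the algebraic closure of the compositum of the fields $\sigma^{-m_i}F$. Put
$$P_0=P\cap\Omega_{>0},\qquad \fr n=\fr u(\tilde M/\Omega_{>0}),\qquad \fr n'=\fr u(\tilde M/\Omega_{\ge0}).$$
Modulo $\fr n'$ the cocycle $g_{\tilde M}$ is defined over $P\cap\Omega_{\ge0}$. So it has a value at $(\mathrm{id},\tau)$, which lies in $\fr n/\fr n'$. Let $\fr h/\fr n'$ be the smallest subalgebra containing this value.

Let $\mathcal L$ be the lattice of good ideals $\fr a$ of $\fr u(\tilde M)$ with $\fr n'\subseteq\fr a\subseteq\fr n$. For $\fr a\in\mathcal L$, let $P_{\fr a}$ be the smallest algebraically closed field containing $P_0$ over which $g_{\tilde M}$ is defined modulo $\fr a$. Put
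$$d(\fr a)=\td(P_{\fr a}/P_0),\qquad\rho(\fr a)=\dim\fr n/(\fr a+\fr h).$$
Thus $d$ counts parameters and $\rho$ counts relations. Theorem~\ref{ax}, applied on $P_{\fr a}\subseteq\Omega_{\ge0}$, gives
\begin{equation}\label{asineq}
\rho(\fr a)<d(\fr a)\quad\text{if }\fr a\ne\fr n,\qquad \rho(\fr n)=d(\fr n)=0.
\end{equation}
The field $P_{\fr a\cap\fr b}$ is algebraic over $P_{\fr a}P_{\fr b}$, and $P_{\fr a+\fr b}\subseteq P_{\fr a}\cap P_{\fr b}$. Also $(\fr a\cap\fr b)+\fr h\subseteq(\fr a+\fr h)\cap(\fr b+\fr h)$. Hence
\begin{equation}\label{submod}
\begin{aligned}
d(\fr a\cap\fr b)+d(\fr a+\fr b)&\le d(\fr a)+d(\fr b),\\
\rho(\fr a\cap\fr b)+\rho(\fr a+\fr b)&\ge\rho(\fr a)+\rho(\fr b).
\end{aligned}
\end{equation}

For $J\subseteq\{1,\dots,h\}$ let $M_J=(A_J,x_J)$ be the product of the $M_j$ with $j\in J$. Let $\fr a_{iJ}\in\mathcal L$ be the kernel of the surjection
$$\fr n\longrightarrow\fr u(M_J^i/\Omega_{>0})/\fr u(M_J^i/\Omega_{\ge0}).$$
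Call a block of $\tilde A$ \emph{visible} if it lies in $\Bl(\fr n)\setminus\Bl(\fr n')$. The blocks of $\fr n$ missing from $\fr a_{iJ}$ are exactly the visible blocks which survive in $A_J^i$. With (\ref{prod}), this shows that $\fr a_{iJ}=\bigcap_{j\in J}\fr a_{ij}$.

Put $\fr r_i=\bigcap_{j}\fr a_{ij}$. Modulo $\fr r_i$ the cocycle is defined over the algebraic closure of $P_0\cdot\sigma^{-m_i}F_i$. Since $\sigma^{-m_i}F_{i-1}\subseteq P_0$, we get
\begin{equation}\label{rows}
\sum_{i=1}^r d(\fr r_i)\le\sum_{i=1}^r\td(F_i/F_{i-1})=\td(F/F_0).
\end{equation}

\subsection{The case of factors unrelated by Frobenius}

\begin{Claim}\label{layer}
Suppose that $A_J^1,\dots,A_J^r$ have pairwise no common factor. Put $\fr c=\bigcap_i\fr a_{iJ}$ and $c_J=\sum_{j\in J}c_j$. Then $\rho(\fr c)\ge c_J$.
\end{Claim}

\begin{proof}
Put $\fr f_i=\fr u(M_J/F_i)$. These are ideals, with $\fr f_0\supseteq\dots\supseteq\fr f_r=0$. By definition $\fr n/\fr c$ embeds in the product Lie algebra
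$$\fr e=\prod_{i=1}^r\fr f_{i-1}/\fr f_i.$$
Let $\delta$ be the sum of $\dim\alpha^+$ over the visible blocks $\alpha$ which survive in some $A_J^i$. By the hypothesis and (\ref{prod}), $B(\fr n)$ maps onto $\prod_iB(M_J^i/\Omega_{>0})$. Therefore
$$\dim B(\fr n)/B(\fr c)=\sum_i\dim B(M_J/F_{i-1})/B(M_J/F_i)=\dim A_J,$$
the last equality by Lemma~\ref{good}. By (\ref{dim}), $\dim\fr n/\fr c=\dim A_J+\delta$. It is thus enough to find a subalgebra of $\fr e$, of dimension at most $\dim A_J-c_J+\delta$, which contains the image of $\fr h$.

Choose a transcendence basis $t$ of $F$ adapted to the $F_i$, and choose $S$ for $M$ as in Section~\ref{motive}. Enlarging $S$, we may assume that the Galois group of $S^\natural$ over $S$ preserves each block of $A_J$. The inclusion $S\to\Omega$ is a limit of homomorphisms $\xi_n:S\to K_n$. Extend these to $S^\natural$. After composing them with one automorphism of $S^\natural$ over $S$, their limit is the inclusion of $S^\natural$.

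For almost all $n$, $\xi_n$ sends the part of $t$ lying in $F_0$ into $k_n$. So the value
$$g_n=g_{M_J}(\xi_n,\tau_n\xi_n)$$
lies in $\fr f_0$. Let $\fr h_n$ be the smallest subalgebra containing it.

\medskip\noindent{\em Step 1: $\dim\fr h_n\le\dim A_J-c_J+\delta$ for almost all $n$.}

There is an endomorphism $\phi$ of $A_{J,n}$ which kills $x_{J,n}$ and has image of dimension $c_J$. It extends to a morphism $\tilde\phi$ from the $1$-motive $M_{J,n}$ to $A_{J,n}$. By functoriality every $y\in\fr h_n$ satisfies $\tilde\phi y=\bar y\tilde\phi$, where $\bar y$ is the image of $y$ in $\fr u(A_J)$. So the kernel of $\fr h_n\to\fr u(A_J)$ is killed by $\phi$, and has dimension at most $\dim A_J-c_J$.

We now bound the image. By Lemma~\ref{good}, $\fr u(A_J/F_0)$ is a product of Lie algebras $\fr b_1\times\dots\times\fr b_r$, where $\fr b_i$ is the sum of the $\alpha^+$ with $\alpha\in\Bl(\fr f_{i-1})\setminus\Bl(\fr f_i)$. Consider the homomorphism
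$$\fr u(\tilde A)\longrightarrow\prod_i\fr u(A_J^i)\longrightarrow\prod_i\fr b_i.$$
It kills every block not counted in $\delta$. So its image $\fr b$ has dimension at most $\delta$.

Choose a ring $\tilde S$ for $\tilde A$ as in Section~\ref{motive}, containing all the $\sigma^{-m_i}S$. Write its inclusion in $\Omega$ as a limit of maps $\eta_n:\tilde S\to K_n$, and extend them to $\tilde S^\natural$. The value $g_{\tilde A}(\eta_n,\tau_n\eta_n)$ lies in $\fr u(\tilde A)$, so it maps into $\fr b$. For almost all $n$, the map $\eta_n\sigma^{-m_i}$ agrees on $S$ with $\mathrm{Frob}^{-m_{i,n}}\xi_n$. On $S^\natural$ they agree up to a Galois automorphism. Both Galois automorphisms and powers of $\mathrm{Frob}^s$ act on the Lie algebra $\fr b_i$ by automorphisms. Hence an automorphism of $\prod\fr b_i$ carries the image of $g_n$ into $\fr b$. So the image of $\fr h_n$ has dimension at most $\delta$.

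\medskip\noindent{\em Step 2: passage to the limit.}

Choose complements $\fr f_{i-1}=E_i\oplus\fr f_i$. This identifies $\fr f_0=\bigoplus E_i$ with $\fr e$ as an isocrystal. Let $D_n$ act on $E_i$ as $\mathrm{Frob}^{-m_{i,n}}$, that is, as $p^{-\lambda m_{i,n}}$ in slope $\lambda$. Transport the bracket of $\fr f_0$ by $D_n$. Its component
$$(E_i)_\lambda\times(E_{i'})_{\lambda'}\to E_l$$
vanishes unless $l\ge i,i'$, and it gets multiplied by $p$ to the power
$$\lambda(m_{i,n}-m_{l,n})+\lambda'(m_{i',n}-m_{l,n}).$$
This exponent tends to $+\infty$ unless $i=i'=l$. So the transported brackets converge $p$-adically to the bracket of $\fr e$.

The sub-isocrystals of $\fr e$ form a compact space: a finite union of products of Grassmannians over $p$-adic division algebras. So the $D_n\fr h_n$ have a limit $\fr h_\infty$. It is a subalgebra of $\fr e$, of the same dimension as almost all $\fr h_n$.

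Modulo $\fr f_i$, the series $g_{M_J}$ has coefficients in $F_i$ and involves only the variables attached to $t\cap F_i$. Apart from those attached to $F_0$, which vanish, these variables have $u$-order comparable to $p^{m_{i,n}}$ at $(\xi_n,\tau_n\xi_n)$. So after applying $\mathrm{Frob}^{-m_{i,n}}$, only a fixed finite set of terms matters modulo any given power of $u$. Hence $D_ng_n$ converges coefficient by coefficient. Its limit $\gamma$ is the image in $\fr e$ of the value of $g_{\tilde M}$ at $(\mathrm{id},\tau)$.

Choose projectors $\pi_n\to\pi$ of $\fr e$ with kernels $D_n\fr h_n$ and $\fr h_\infty$. Then $\pi(D_ng_n)=(\pi-\pi_n)(D_ng_n)$. The $u$-order of $D_ng_n$ is bounded away from $0$, and $\pi-\pi_n$ tends to $0$. So the $u$-order of $\pi(D_ng_n)$ tends to infinity, and $\pi(\gamma)=0$. Thus $\fr h_\infty$ contains $\gamma$, and hence the image of $\fr h$.
\end{proof}

\subsection{The general case}\label{sorting}

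Let $C_j$ be the simple factor of $A_j$. Write $j\prec j'$ if $C_{j'}$ is isogenous to $\sigma^{-m}C_j$ for some $m\gg0$. We never have $j\prec j$. Indeed $F(C_j)$ would then be stable under $\sigma^m$, whereas its set of scales is finite and nonempty. Finite Frobenius twists are isogenous to each other, and the $C_j$ are pairwise non-isogenous. So $\{1,\dots,h\}$ splits into classes, each totally ordered by $\prec$, with no relation between different classes.

Let $J_l$ consist of the $l$-th element of each class which has at least $l$ elements. The $J_l$ partition $\{1,\dots,h\}$, and each satisfies the hypothesis of Claim~\ref{layer}. Putting $\fr c_l=\bigcap_i\fr a_{iJ_l}$, we obtain
\begin{equation}\label{cols}
\sum_l\rho(\fr c_l)\ge c_1+\dots+c_h.
\end{equation}

To compare (\ref{rows}) and (\ref{cols}) we use the uncrossing procedure familiar from the theory of submodular functions. Given a finite sequence in $\mathcal L$, we \emph{sort} it into a chain $\fr s^1\subseteq\fr s^2\subseteq\cdots$ as follows. Begin with $\fr s^l=\fr n$ for all $l\ge1$, and put $\fr s^0=\fr n'$. Insert the terms in order. Inserting $\fr a$ replaces the $\fr s^l$, $l\ge1$, simultaneously by
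$$\fr s^l\cap(\fr a+\fr s^{l-1}).$$
Inserting $\fr n$ changes nothing. An insertion is a succession of steps, each replacing two ideals by their intersection and their sum. So by (\ref{submod}), sorting does not increase the sum of the values of $d$, and does not decrease the sum of the values of $\rho$.

Let $(\fr r^l)$ and $(\fr c^l)$ be the chains obtained by sorting $(\fr r_i)$ and $(\fr c_l)$.

\begin{Claim}\label{compare}
$\fr r^l\subseteq\fr c^l$ for all $l$.
\end{Claim}

\begin{proof}
We first show that $B(\fr r^l)=B(\fr c^l)$. Fix a simple abelian variety $C$ over $\Omega$, and let $B_C(\fr a)$ be the $C$-isotypic part of $B(\fr a)$. The map $B_C$ is a lattice homomorphism, so it commutes with sorting. We have $B_C(\fr a_{ij})=B_C(\fr n)$ unless $\sigma^{-m_i}C_j$ is isogenous to $C$.

For each $i$ there is at most one such $j$. List these pairs as $(i_1,j_1),\dots,(i_q,j_q)$, with $i_1<\dots<i_q$. As the scales decrease, $j_1\prec\dots\prec j_q$. So the $j$'s lie in distinct sets $J_l$, in increasing order of $l$. Apart from terms equal to $B_C(\fr n)$, the sequences $(B_C(\fr r_i))_i$ and $(B_C(\fr c_l))_l$ therefore both read
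$$B_C(\fr a_{i_1j_1}),\ \dots,\ B_C(\fr a_{i_qj_q}).$$
They sort to the same chain.

Next let $\alpha$ be a visible block. It is missing from the $l$-th term of a sorted chain exactly when it is missing from at least $l$ terms of the sequence. Suppose it is missing from $\fr c^l$. Then it is missing from some $\fr c_{l'}$ with $l'\ge l$. So it survives in some $A_j^i$, where the class of $j$ has at least $l$ elements.

For each $j'$ in this class, choose $m'$, divisible by $s$, with $\sigma^{-m'}C_{j'}$ isogenous to $\sigma^{-m_i}C_j$. For different $j'$ the $m'$ are at infinite distance from each other. The visible block $\alpha$ survives in $\sigma^{-m'}C_{j'}$, which is defined over $\sigma^{-m'}F$. So this field has different intersections with $\Omega_{>0}$ and $\Omega_{\ge0}$. Hence $m'$ is at finite distance from a scale $m_{i'}$, and $\alpha$ survives in $A_{j'}^{i'}$.

This gives at least $l$ indices $i'$ such that $\alpha$ is missing from $\fr r_{i'}$. So $\alpha$ is missing from $\fr r^l$. Thus $\Bl(\fr r^l)\subseteq\Bl(\fr c^l)$, and the claim follows.
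\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{core}]
By (\ref{cols}), sorting and Claim~\ref{compare},
$$0<\sum_jc_j\le\sum_l\rho(\fr c_l)\le\sum_l\rho(\fr c^l)\le\sum_l\rho(\fr r^l).$$
In particular some $\fr r^l$ differs from $\fr n$. So by (\ref{asineq}), sorting and (\ref{rows}),
\[
\sum_l\rho(\fr r^l)<\sum_ld(\fr r^l)\le\sum_id(\fr r_i)\le\td(F/F_0).\qedhere
\]
\end{proof}

\subsection{Proving Zilber--Pink and Mordell--Lang}\label{end}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume $X\subseteq\mathbb A^N$. Suppose the theorem fails. As $k$ is countable, there is a sequence of points $\xi_n$ violating the inequality, with only finitely many terms in any proper closed subset. We may assume that $e=\td(k(\xi_n)/k)$ and the $c_j=c_j(\xi_n)$ do not depend on $n$. So
$$\sum_jc_j\ge\dim X-e+1.$$
Discard the factors with $c_j=0$. The remaining $A_{j,\xi_n}$ are not isotrivial, and in particular $e\ge1$.

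Let $L$ be an $(e-1)\times N$ matrix of indeterminates. Put $K_n=k(L,\xi_n)^{\alg}$ and $k_n=k(L,L\xi_n)^{\alg}$. Then $K_n$ has transcendence degree $1$ over $k_n$. If $f\in k(\xi_n)^{\alg}$ is not in $k$, then $f$ and the entries of $L\xi_n$ are algebraically independent over $k(L)$. So $k_n\cap k(\xi_n)^{\alg}=k$. By Lemma~\ref{isog}, $A_{j,\xi_n}$ is not isogenous to an abelian variety over $k_n$.

In the ultraproduct, $\xi=(\xi_n)$ is a generic point of $X$ over $k(L)$. So Proposition~\ref{core} applies to $F=k(L,\xi)^{\alg}$ and $M=(A_\xi,x(\xi))$. The field $F\cap\Omega_\infty$ contains $L$ and $L\xi$. We get $\sum c_j<\dim X-(e-1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{pink}]
Replace $X$ by a finite cover of a dense open subset, and $A$ by an isogenous scheme. We may then assume that $(*)$ holds, and that all endomorphisms of the geometric generic fibre are defined over $X$. The data descend to a finitely generated extension $k(Z)\subseteq K$, and spread out over an irreducible $k$-variety $\mathcal X$ dominating $Z$. A point $z\in X(K)$ gives a point of $\mathcal X$ above the generic point of $Z$, and this point has codimension at most $\dim X$. By Theorem~\ref{main},
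$$\sum_jc_j(z)\le\dim X$$
for all $z$ outside a proper closed subset of $X$. This gives the isotypic case.

In general, the generic fibre of a flat subgroup scheme of codimension $c$ is killed by an endomorphism $(\phi_1,\dots,\phi_h)$ whose image has dimension $c$. By flatness this endomorphism kills the whole subgroup scheme, and its image has the same dimension in every fibre. If $x(z)$ lies in the subgroup scheme and $A_z$ is traceless, it follows that $\sum c_j(z)\ge c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rml}]
Let $\gamma=(\gamma_1,\dots,\gamma_q)$ be generators of $\Gamma$. Replacing $\gamma$ by a multiple, and $X$ by a finite cover of an open subset, we may assume that $\gamma$ generates the generic fibre of an abelian subscheme $B\subseteq A^q$. Then $(x,\gamma)$ generates the generic fibre of $A\times B$. Otherwise it would be killed by a nonzero homomorphism to $A$, which would give $\psi x\in\mathcal E\Gamma$ with $\psi\ne0$.

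A relation $nx(z)=\sum n_i\gamma_i(z)$ with $n>0$ puts $(x,\gamma)(z)$ in the kernel of a surjective homomorphism $A\times B\to A$. This kernel is flat of codimension $>\dim X$. If $A_z$ is traceless then so is $A_z\times B_z$, and Corollary~\ref{pink} applies.
\end{proof}

Finally we return to the question recalled in \cite{BBP}. Let $A$ be a traceless abelian variety over $K$, and let $\Gamma$ be the group of all division points of a finitely generated subgroup. Let $X\subseteq A$ be irreducible and closed, with $X\cap\Gamma$ dense in $X$. After translating by a point of $X\cap\Gamma$ and shrinking $A$, we may assume that $X$ contains $0$ and generates $A$. Then no nonzero endomorphism of $A$ is constant on $X$. Corollary~\ref{rml}, applied to the tautological section of $A\times X\to X$, forces $\dim X=\dim A$. So the original $X$ was a translate of an abelian subvariety.

\end{document}
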